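\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\title{\Large\bfseries The asymptotic Tur\'an density of simplices\\
and complete hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-simplex of $k$-element sets consists of all $k$-element subsets
of a set of size $k+1$. Forbidding it is the boundary case left out of
the Erd\H{o}s--Chv\'atal and Keevash--Mubayi conjectures, and it is
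Tur\'an's problem for the complete hypergraph $K_{k+1}^k$.
We prove that the Tur\'an density of this hypergraph is $1-(1+o(1))/k$
as $k\to\infty$, answering a question of Pikhurko.
More generally, for every fixed $R\ge1$, the least number of
$k$-element subsets of an $n$-element set needed to place one inside
every set of size $k+R$ is $(1+o(1))\binom nk/\binom{k+R}{R}$ as
$k\to\infty$, uniformly in $n\ge k+R$.
Thus the counting bound, previously known to be tight up to a factor
depending on $R$, is asymptotically exact.
\end{abstract}

\noindent\hspace*{1.5em}\textbf{AMS Classification:} 05D05; 05C65; 05B40\\
\hspace*{1.5em}\textbf{Keywords:} Simplices; Tur\'an density;
Tur\'an systems; Covering designs.

\section{Introduction}\label{sec:introduction}

Let $[n]=\{1,\ldots,n\}$, and denote the family of $k$-element subsets
of a set $X$ by $\binom Xk$. A \textit{$d$-simplex} consists of $d+1$
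sets with no common point, any $d$ of which do have a common point.
The Erd\H{o}s--Chv\'atal conjecture~\cite{Chvatal} predicted that, for
$k>d\ge2$ and $n\ge k(d+1)/d$, at most $\binom{n-1}{k-1}$ members of
$\binom{[n]}k$ can be chosen without creating a $d$-simplex.
Following work of Frankl and F\"uredi~\cite{FF}, Mubayi and
Verstra\"ete~\cite{MV}, Keller and Lifshitz~\cite{KL} and
Currier~\cite{Currier}, it was recently proved by Huang~\cite{Huang}.
Wu and Feng~\cite{WF} then confirmed the conjecture of Keevash and
Mubayi~\cite{KM} that it is enough to forbid the simplices whose union
has at most $2k$ points.

These theorems leave out one dimension. In a $d$-simplex, choose a
common point for each $d$ of the members. This gives $d+1$ distinct
points, and every member contains $d$ of them. Hence there is no
$d$-simplex of $k$-element sets when $d>k$, while for $d=k$ the only one
is $K_{k+1}^k$. Here $K_s^k$ denotes the family of all $k$-element
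subsets of an $s$-element set. The missing case of the simplex problem
is therefore the first case of Tur\'an's problem~\cite{Turan} from
1941, which asks for the maximum size $\operatorname{ex}(n,K_s^k)$ of a
subfamily of $\binom{[n]}k$ with no copy of $K_s^k$.

It is customary to count the missing sets. For $n\ge s>k$, a
\textit{Tur\'an $(n,s,k)$-system} is a family
$\mathcal G\subseteq\binom{[n]}k$ such that every member of
$\binom{[n]}s$ contains a member of $\mathcal G$. Its least possible
size is $T(n,s,k)=\binom nk-\operatorname{ex}(n,K_s^k)$. By
averaging~\cite{KNS}, the ratio $T(n,s,k)/\binom nk$ is nondecreasing
in $n$. If $t(s,k)$ denotes its limit, then
\begin{equation}\label{eq:counting}
 \binom sk^{-1}\le\frac{T(n,s,k)}{\binom nk}\le t(s,k)
 \qquad\text{for every }n\ge s.
\end{equation}
We call the first inequality the \textit{counting bound}. The
\textit{Tur\'an density} of $K_s^k$ is $\pi(K_s^k)=1-t(s,k)$. The exact
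value is not known for any $s>k\ge3$; see the
surveys~\cite{deCaenSurvey,Keevash,SidorenkoSurvey}.

Much of the work on this problem concerns the range in which $R=s-k$ is
fixed and $k\to\infty$. De Caen~\cite{deCaen} proved that
$t(s,k)\ge1/\binom{s-1}{k-1}$. In this range his bound is
asymptotically the same as the counting bound, and for the simplex it
reads $t(k+1,k)\ge1/k$. In the other direction, Kim and
Roush~\cite{KR} showed that $t(k+1,k)\le(1+2\ln k)/k$. The numerator was
reduced to $\ln k+O(1)$ by Frankl and R\"odl~\cite{FR} and to
$(\frac12+o(1))\ln k$ by Sidorenko~\cite{Sidorenko}.
De Caen~\cite{deCaenSurvey} conjectured that $k\,t(k+1,k)\to\infty$.
Pikhurko~\cite{Pikhurko} disproved this by showing that
$t(k+1,k)\le4.911/(k+1)$ for large $k$, and Gao, Kuang, Pikhurko and
Wang~\cite{GKPW} recently improved his bound. Pikhurko ended his paper
with the following question.

\begin{problem}[Pikhurko~\cite{Pikhurko}]\label{prob:main}
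Is $t(k+1,k)=(1+o(1))/k$ as $k\to\infty$?
\end{problem}

For larger fixed $R$ the gap was wider. Frankl and R\"odl~\cite{FR}
proved that $t(k+R,k)$ exceeds the counting bound by a factor of at most
$(1+o(1))R(R+4)\ln k$. Pikhurko~\cite{Pikhurko} replaced this factor by
a constant depending on $R$, which grows like $R\ln R$. Liu and
Pikhurko~\cite{LP} extended the latter estimate to $R=o(\sqrt k)$.
We answer Problem~\ref{prob:main} affirmatively and show that the
correct factor is $1+o(1)$ for every fixed $R$.

\begin{theorem}\label{thm:main}
For every integer $R\ge1$ and every $\varepsilon>0$, there is $k_0$
such that, for all $k\ge k_0$ and all $n\ge k+R$,
\[
 \frac{\binom nk}{\binom{k+R}{R}}
 \le T(n,k+R,k)
 \le(1+\varepsilon)\frac{\binom nk}{\binom{k+R}{R}}.
\]
In particular, as $k\to\infty$ with $R$ fixed,
\[
 \pi(K_{k+1}^k)=1-\frac{1+o(1)}{k}
 \qquad\text{and}\qquad
 \pi(K_{k+R}^k)=1-\frac{R!+o(1)}{k^R}.
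\]
\end{theorem}

The theorem can also be read as a statement about designs. Let
$C(n,b,j)$ be the least number of $b$-element subsets of $[n]$ that
together cover all $j$-element subsets. R\"odl~\cite{Rodl} proved the
conjecture of Erd\H{o}s and Hanani that
$C(n,b,j)=(1+o(1))\binom nj/\binom bj$ for fixed $b$ and $j$. Taking
complements gives $C(n,b,j)=T(n,n-j,n-b)$. Thus, for bounded $b-j$,
Theorem~\ref{thm:main} extends R\"odl's formula to blocks of any size,
provided only that $n-b\to\infty$.

\begin{corollary}\label{cor:designs}
Let $R\ge1$ be fixed. As $n-b\to\infty$, uniformly in $b\ge R$,
\[
 C(n,b,b-R)=(1+o(1))\frac{\binom{n}{b-R}}{\binom{b}{R}}.
\]
\end{corollary}

The heart of the proof is the case $R=1$. We colour the $k$-element
sets with about $k$ colours so that a typical set of size $k+1$
contains almost every colour. A uniformly random colouring achieves
only a proportion $1-1/e$. Starting from any colouring, we take many
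independent copies and add a small class of new points. Deleting a new
point is made to produce a colour that no deletion of an old point
produces. For this, the colour has to depend on the old points in a new
way, which threatens to destroy what has already been achieved. We
prevent the damage by a recursion on the subspaces of a binary vector
space of bounded dimension, so that only boundedly many copies are ever
consulted. For general $R$, we divide the ground set into parts, use
the parities of the part sizes to select $R$ parts, and delete one
point from each.

Several ingredients come from earlier work. Weighted sums of part sizes
were used for Tur\'an systems by Kim and Roush~\cite{KR} and by Frankl
and R\"odl~\cite{FR}. Linear independence over finite fields was used
for a different Tur\'an problem by Ellis, Ivan and Leader~\cite{EIL}.
Proceeding by many small random steps is the principle of R\"odl's
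nibble~\cite{Rodl}. Our last step, which removes the few uncovered sets,
is the recursion of Pikhurko~\cite{Pikhurko}, itself modelled on
constructions of covering codes such as~\cite{CEK,KSV}. We make no
attempt to estimate $k_0$.

Section~\ref{sec:colouring} constructs the colouring, and
Section~\ref{sec:parity} gives the rule for selecting $R$ parts. The
two are combined in Section~\ref{sec:completion} to prove
Theorem~\ref{thm:main}.

\section{Colouring one-point deletions}\label{sec:colouring}

A \textit{sample} is a finite subset of $[0,1]$. A \textit{uniform
sample of size $n$} consists of $n$ independent uniform points. A
\textit{Poisson sample of mean $\lambda$} is a uniform sample whose size
has the Poisson distribution with mean $\lambda$. When we restrict a
sample to an interval, we always rescale the interval to $[0,1]$. The
restrictions of a Poisson sample to disjoint intervals are independent
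Poisson samples, with means proportional to the lengths of the
intervals.

A \textit{colouring} is a measurable map $h$ from samples to a finite
set. We write $Z-x$ for $Z\setminus\{x\}$ and put
\[
 N_h(Z)=|\{h(Z-x):x\in Z\}|.
\]
The aim of this section is the following theorem.

\begin{theorem}\label{thm:colouring}
Let $\varepsilon>0$. For every sufficiently large integer $q$, there is
a colouring $h$ with values in $\ZZ_q$ such that
\[
 \E N_h(Z)\ge(1-\varepsilon)q
\]
whenever $Z$ is a uniform sample of size $n$ and $|n-q|\le q^{2/3}$.
\end{theorem}

We first attach a small vector space to every sample. Subspaces of
$\FF_2^D$ for different values of $D$ are regarded as different objects.
A \textit{hyperplane} of a space is a subspace of codimension one.

\begin{lemma}\label{lem:subspaces}
Let $m\ge2$. One can assign to every sample $F$, measurably, an integer
$D(F)$ and a subspace $W(F)$ of $\FF_2^{D(F)}$ with the following
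property. Call $F$ \textup{regular} if $\dim W(F)<2m$ and the spaces
$W(F-x)$, $x\in F$, are distinct subspaces of $\FF_2^{D(F)}$, each
having $W(F)$ as a hyperplane. Then a Poisson sample of mean $f$ is
regular with probability at least $1-2/m-o(1)$ as $f\to\infty$.
\end{lemma}

\begin{proof}
For a sample $F$ of size $n$, put $D=D(F)=m\lceil n/m\rceil+m$. Let
$v_x\in\FF_2^D$ consist of the first $D$ binary digits of $x$, and put
\[
 W(F)=\{w\in\FF_2^D:w\cdot v_x=0\text{ for every }x\in F\}.
\]
Suppose that $n\not\equiv1\pmod m$ and that the vectors $v_x$, $x\in F$,
are linearly independent. Then $\dim W(F)=D-n<2m$. For each $x\in F$ we
have $D(F-x)=D$, and $W(F-x)$ contains $W(F)$ and has dimension $D-n+1$.
Since $W(F-x)\cap W(F-y)=W(F)$ for $x\ne y$, these spaces are distinct.
Hence $F$ is regular.

For a Poisson sample of mean $f$, the probability that
$n\equiv1\pmod m$ tends to $1/m$. Given $n$, the vectors $v_x$ are
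independent and uniform, so they are linearly dependent with
probability at most $\sum_{i=0}^{n-1}2^{i-D}\le2^{-m}\le1/m$.
\end{proof}

A \textit{scheme} is a triple $(\Gamma,\lambda,h)$, where $\Gamma$ is a
finite abelian group, $\lambda\ge0$, and $h$ is a colouring with values
in $\Gamma$. Put
\[
 \Lambda_h(Z)=\{h(Z-x)-h(Z):x\in Z\}\subseteq\Gamma,
\]
so that $|\Lambda_h(Z)|=N_h(Z)$. The \textit{coverage} and the
\textit{load} of the scheme are, respectively,
\[
 \alpha=\frac{\E|\Lambda_h(Z)|}{|\Gamma|}
 \qquad\text{and}\qquad
 \beta=\frac{\lambda}{|\Gamma|},
\]
where $Z$ is a Poisson sample of mean $\lambda$. The next lemma says
that a small additional load can be converted almost entirely into
coverage, however large the coverage already is.

\begin{lemma}\label{lem:step}
Let $0<c<1$. If there is a scheme with coverage $\alpha<1$ and load
$\beta$, then there is a scheme with coverage $\alpha'$ and load
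$\beta'$ satisfying
\[
 \alpha'\ge\alpha+(1-c)c(1-\alpha),
 \qquad
 \beta'=\beta+c(1-\alpha).
\]
\end{lemma}

\begin{proof}
Let $(\Gamma,\lambda,h)$ be the given scheme, and put $p=1-\alpha$.
Choose positive integers $m$ and $L$ such that
\begin{equation}\label{eq:parameters}
 \frac2m\le\frac c8
 \qquad\text{and}\qquad
 \bigl(1-p^{4^m}\bigr)^L\le\frac c8,
\end{equation}
and let $W(\cdot)$ be given by Lemma~\ref{lem:subspaces}. Let $M$ be a
large integer. Asymptotic notation in this proof refers to
$M\to\infty$, with all the preceding data fixed. Put
\[
 \Gamma'=\Gamma\times\ZZ_M,\qquad
 f=cp|\Gamma'|,\qquad
 \lambda'=M\lambda+f.
\]
Then $\lambda'/|\Gamma'|=\beta+cp$, as required. We call the second
coordinate of an element of $\Gamma'$ its \textit{block}.

Divide $[0,1]$ into $M$ intervals of length $\lambda/\lambda'$ and one
of length $f/\lambda'$. Restriction to these intervals identifies a
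sample with a pair $(\mathbf Z,F)$, where
$\mathbf Z=(Z_a)_{a\in\ZZ_M}$. For a Poisson sample of mean $\lambda'$,
the $Z_a$ and $F$ are independent Poisson samples of means $\lambda$
and $f$, respectively.

\textbf{We define a random colouring $h'$ with values in $\Gamma'$.}
Choose uniform elements $w_a\in\Gamma$ for $a\in\ZZ_M$. For every $D$,
every subspace $U$ of $\FF_2^D$ of dimension at most $2m$, and every
$j\in[L]$, choose a uniform element $u(U,j)\in\Gamma'$. All these
choices are independent of one another and of the sample. Put
\begin{equation}\label{eq:sum}
 H(\mathbf Z)=\sum_{a\in\ZZ_M}
 \Bigl(\bigl(h(Z_a),0\bigr)-|Z_a|\,(w_a,a)\Bigr)\in\Gamma'.
\end{equation}
Deleting a point $y\in Z_a$ adds
$\bigl(h(Z_a-y)-h(Z_a)+w_a,\,a\bigr)$ to $H(\mathbf Z)$. Call
$(\gamma,a)\in\Gamma'$ \textit{vacant} if it does not arise in this way,
that is, if $\gamma-w_a\notin\Lambda_h(Z_a)$. This depends only on
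$Z_a$ and $w_a$. Since $w_a$ is uniform, each fixed element of $\Gamma'$
is vacant with probability exactly $p$, and these events are mutually
independent for elements in distinct blocks.

For the subspaces $U$ of dimension at most $2m$, we define an index
$J(U)\in[L]$ and an element $g(U)=u(U,J(U))$ by induction on $\dim U$.
An index $j\in[L]$ is \textit{acceptable} for $U$ if
\[
 u(U,j)-g(V)\text{ is vacant for every hyperplane $V$ of $U$}.
\]
This condition is empty when $U$ is the zero space. If there is an
acceptable index, we say that $U$ \textit{succeeds} and let $J(U)$ be
the least one. Otherwise we put $J(U)=1$. For spaces of dimension
greater than $2m$, put $g(U)=0$. The element $g(U)$ depends on
$\mathbf Z$, and we write $g(U;\mathbf Z)$ when this matters. Define
\[
 h'(\mathbf Z,F)=H(\mathbf Z)+g\bigl(W(F);\mathbf Z\bigr).
\]

To describe the dependence of $g$ on $\mathbf Z$, define a \textit{test
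at $U$} to be a quadruple $(U,j,V,i)$, where $V$ is a hyperplane of $U$
and $i,j\in[L]$. Its \textit{value} is $u(U,j)-u(V,i)$, its block is the
block of its value, and it \textit{passes} if its value is vacant. The
outcomes of the tests at the subspaces of $U$ determine $J(U)$ and
whether $U$ succeeds. There are $O(1)$ such tests, and their values do
not depend on $\mathbf Z$ or on the $w_a$.

Let $(\mathbf Z,F)$ be a Poisson sample of mean $\lambda'$, and write
$\Lambda'=\Lambda_{h'}(\mathbf Z,F)$. We estimate $\E|\Lambda'|$ over
both the sample and the random choices.

\textbf{We first count the elements of $\Lambda'$ that are not vacant.}
Given $F$ and the elements $u(U,j)$, the function
$\mathbf Z\mapsto g(W(F);\mathbf Z)$ depends on $Z_a$ for only $O(1)$
blocks $a$. For every other $a$, deleting a point of $Z_a$ changes $h'$
and $H$ by the same amount. Thus $\Lambda'$ contains every nonvacant
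element outside $O(1)$ blocks, and so
\begin{equation}\label{eq:old}
 \E|\{\gamma\in\Lambda':\gamma\text{ is not vacant}\}|
 \ge\alpha|\Gamma'|-O(1).
\end{equation}

\textbf{We next show that deleting a point of $F$ usually gives a vacant
element.}
Condition on a regular $F$, and write $W=W(F)$ and $U_x=W(F-x)$ for
$x\in F$. Deleting $x$ adds
\[
 g(U_x;\mathbf Z)-g(W;\mathbf Z)
\]
to $h'$. Since $W$ is a hyperplane of $U_x$, this element is vacant
whenever $U_x$ succeeds. All the spaces $U_x$ have the same number $\nu$
of hyperplanes, and $1\le\nu\le4^m$. Put $\theta=p^\nu$.

Consider two different tests, with values $u-v$ and $u'-v'$, where
$u,v,u',v'$ are among the independent variables $u(U,j)$. If $u$ and
$u'$ are the same variable, then $v$ and $v'$ are different variables.
Otherwise we may assume that the space belonging to $u$ has dimension
at least that of the space belonging to $u'$, and then $u$ is different
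from each of $v,u',v'$. In both cases some variable has coefficient
$\pm1$ in $(u-v)-(u'-v')$. This difference is therefore uniform in
$\Gamma'$, and the two tests have the same block with probability $1/M$.

Fix $x\in F$. With probability $1-O(1/M)$, the tests at the subspaces of
$U_x$ have distinct blocks. Condition on any values of the $u(U,j)$ for
which this holds. These tests then pass independently, each with
probability $p$. Expose the outcomes of the tests at the proper
subspaces of $U_x$. This determines $J(V)$ for every hyperplane $V$ of
$U_x$. An index $j$ is acceptable for $U_x$ exactly when the $\nu$ tests
$(U_x,j,V,J(V))$ pass. Hence the indices are acceptable independently,
each with probability $\theta$. By \eqref{eq:parameters},
\begin{equation}\label{eq:success}
 \PP(U_x\text{ succeeds}\mid F)
 \ge1-(1-\theta)^L-o(1)\ge1-\frac c8-o(1).
\end{equation}

\textbf{For distinct $x,y\in F$, we claim that}
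\begin{equation}\label{eq:collision}
 \PP\bigl(U_x,U_y\text{ succeed and }g(U_x)=g(U_y)\mid F\bigr)
 \le\frac{1+o(1)}{p|\Gamma'|}.
\end{equation}
Fix $j,l\in[L]$ and condition on the event $u(U_x,j)=u(U_y,l)$, which
has probability $1/|\Gamma'|$ because $U_x\ne U_y$. This identifies two
variables belonging to spaces of the same dimension, and the resulting
variables are again independent and uniform. The only common hyperplane
of $U_x$ and $U_y$ is $W$. Thus the only tests whose values become the
same difference of variables are
\[
 (U_x,j,W,i)\quad\text{and}\quad(U_y,l,W,i),\qquad i\in[L].
\]
Regard each of these pairs as one test. By the argument above, the
tests at the subspaces of $U_x$ and of $U_y$ now have distinct blocks
with conditional probability $1-O(1/M)$. When they do, they pass
independently with probability $p$.

In that case, expose the outcomes at the proper subspaces of $U_x$ and
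of $U_y$. The indices $j$ and $l$ are acceptable for $U_x$ and $U_y$,
respectively, exactly when $2\nu-1$ specified tests pass; the test
involving $W$ is shared. The acceptability of each of the $j+l-2$
smaller indices depends on its own set of $\nu$ further tests.
Consequently, the probability that $j$ and $l$ are the least acceptable
indices is
\[
 (1-\theta)^{j+l-2}p^{2\nu-1}
 =\frac1p\cdot\theta(1-\theta)^{j-1}\cdot\theta(1-\theta)^{l-1}.
\]
The probability in \eqref{eq:collision} is therefore at most
\[
 \frac1{|\Gamma'|}\sum_{j,l\in[L]}
 \left(\frac1p\,\theta(1-\theta)^{j-1}\,\theta(1-\theta)^{l-1}
 +O(1/M)\right)
 \le\frac{1+o(1)}{p|\Gamma'|},
\]
as claimed.

\textbf{Finally, we count the vacant elements of $\Lambda'$.}
Their number is at least the number of $x\in F$ for which $U_x$
succeeds, minus the number of pairs $\{x,y\}$ for which the event in
\eqref{eq:collision} occurs. The error terms in \eqref{eq:success} and
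\eqref{eq:collision} are uniform in $F$. If $F$ is regular and
$\bigl||F|-f\bigr|\le f^{2/3}$, the conditional expectation of this
number is thus at least
\[
 |F|\left(1-\frac c8-o(1)\right)
 -\binom{|F|}2\frac{1+o(1)}{p|\Gamma'|}
 =\left(1-\frac c8-\frac c2-o(1)\right)f.
\]
By Lemma~\ref{lem:subspaces} and Chebyshev's inequality, $F$ has these
two properties with probability at least $1-c/8-o(1)$. Together with
\eqref{eq:old}, this gives
\[
 \frac{\E|\Lambda'|}{|\Gamma'|}
 \ge\alpha+\left(1-\frac{3c}4\right)cp-o(1)
 \ge\alpha+(1-c)cp
\]
for large $M$. Fix values of the $w_a$ and $u(U,j)$ for which the
expectation over the sample is at least its average. Then
$(\Gamma',\lambda',h')$ is the required scheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colouring}]
We may assume that $\varepsilon<1$. Choose $c\in(0,1)$ with
$1/(1-c)\le1+\varepsilon/3$. The trivial group, with $\lambda=0$, gives
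a scheme with $\alpha=\beta=0$. Each application of
Lemma~\ref{lem:step} preserves the inequality $\beta\le\alpha/(1-c)$ and
multiplies $1-\alpha$ by at most $1-c(1-c)$. After finitely many
applications we obtain a scheme $(\Gamma,\lambda,h_0)$ with
\[
 \alpha\ge1-\varepsilon/3
 \qquad\text{and}\qquad
 \beta\le1+\varepsilon/3.
\]

Now let $q\to\infty$, and put
$M=\lfloor q/\max\{\lambda,|\Gamma|\}\rfloor$. Choose $M$ disjoint
intervals of length $\lambda/q$ in $[0,1]$, and let $Z_a$, $a\in\ZZ_M$,
be the restrictions of a sample $Z$ to them. Define
\[
 h(Z)=\Bigl(\sum_{a}h_0(Z_a),\ -\sum_a a|Z_a|\Bigr)\in\Gamma\times\ZZ_M.
\]
There are at most $q$ colours, so we may rename them as elements of
$\ZZ_q$. As in \eqref{eq:sum}, deletions from different $Z_a$ give
different colours. Hence $N_h(Z)\ge\sum_aN_{h_0}(Z_a)$.

If $Z$ is a uniform sample of size $n$, then $Z_a$ is a uniform sample
whose size is binomial with parameters $n$ and $\lambda/q$. Uniformly
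for $|n-q|\le q^{2/3}$, this distribution tends in total variation to
the Poisson distribution with mean $\lambda$. Since
$N_{h_0}\le|\Gamma|$, we obtain
\[
 \E N_h(Z)\ge M\bigl(\alpha|\Gamma|-o(1)\bigr)
 \ge\left(\frac{1-\varepsilon/3}{1+\varepsilon/3}-o(1)\right)q
 \ge(1-\varepsilon)q
\]
for all large $q$.
\end{proof}

\section{Selecting $R$ parts by parity}\label{sec:parity}

From now on, $R\ge1$ is fixed. For $A\subseteq[M]$, let
$\one_A\in\FF_2^M$ be its indicator vector. If a set is divided into $M$
parts and one point is deleted from each part indexed by $A$, then
$\one_A$ is added to the vector of parities of the part sizes. With this
in mind, for $C\subseteq\FF_2^M$ and $y\in\FF_2^M$ define
\[
 X_C(y)=\left|\left\{A\in\binom{[M]}R:y+\one_A\in C\right\}\right|.
\]
Taking $y$ uniformly at random, put
\[
 a(C)=\PP\bigl(X_C(y)\ge1\bigr),
 \qquad
 b(C)=\E X_C(y)=\binom MR\frac{|C|}{2^M}.
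\]
Observe that $\PP(X_C(y)\ge2)\le b(C)-a(C)$. We need a set $C$ for which
almost every $y$ selects exactly one $A$.

\begin{lemma}\label{lem:parity}
For every $\varepsilon>0$, there are arbitrarily large $M$ and sets
$C\subseteq\FF_2^M$ such that $a(C)\ge1-\varepsilon$ and
$b(C)\le1+\varepsilon$.
\end{lemma}

The proof uses the following form of the nibble, due to Frankl and
R\"odl~\cite{FRcover} and Pippenger; see~\cite{PS}. Repeated edges are
allowed and are counted with multiplicity.

\begin{theorem}[Frankl--R\"odl, Pippenger]\label{thm:nibble}
For every integer $\ell\ge2$ and every $\varepsilon>0$, there is
$\delta>0$ with the following property. Suppose that in an
$\ell$-uniform hypergraph on $N$ vertices, every vertex lies in exactly
$\Delta>0$ edges and every two vertices lie in at most $\delta\Delta$
edges. Then the vertices can be covered by at most
$(1+\varepsilon)N/\ell$ edges.
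\end{theorem}

\begin{lemma}\label{lem:words}
Let $M\ge R$, $0<\sigma\le1$ and $\varepsilon>0$, and let $\Sigma$ be a
set whose size $q$ is sufficiently large in terms of these parameters.
Let $\mathcal A\subseteq\binom{[M]}R$, and let $\mathcal B$ be a family
of subsets of $[M]$ such that every member of $\mathcal A$ lies in
exactly $t$ members of $\mathcal B$. Let $E_B\subseteq\Sigma^M$,
$B\in\mathcal B$, be independent events of probability $\sigma$ under
the uniform measure. Suppose that, for every $A\in\mathcal A$,
\begin{itemize}
\item[\textup{(i)}] the events $E_B$ with $B\supseteq A$ do not depend
on the coordinates in $A$;
\item[\textup{(ii)}] conditionally on any values of the coordinates
outside $A$, the events $E_B$ with $B\not\supseteq A$ are independent
and have probability $\sigma$.
\end{itemize}
Then there is $\mathcal D\subseteq\Sigma^M$ with
$|\mathcal D|\le(1+\varepsilon)\sigma^tq^{M-R}$ such that, for every
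$A\in\mathcal A$, each word in
$\bigcap_{B\in\mathcal B,\,B\supseteq A}E_B$ agrees outside $A$ with a
word of $\mathcal D$.
\end{lemma}

\begin{proof}
An empty intersection is understood to be $\Sigma^M$. Write
$\omega_{-A}$ for the restriction of a word $\omega$ to
$[M]\setminus A$. Form a hypergraph whose vertices are the pairs
$(A,\omega_{-A})$ with $A\in\mathcal A$ and
$\omega\in\bigcap_{B\supseteq A}E_B$. By (i) and independence, there are
$|\mathcal A|\sigma^tq^{M-R}$ vertices. For every
$\omega\in\bigcap_{B\in\mathcal B}E_B$, include the edge
$\{(A,\omega_{-A}):A\in\mathcal A\}$.

By (i) and (ii), every vertex has degree
$\sigma^{|\mathcal B|-t}q^R\ge\sigma^{2^M}q^R$. Two vertices with the
same first entry lie in no common edge. Two vertices with first entries
$A\ne A'$ determine $\omega$ outside $A\cap A'$, so they lie in at most
$q^{R-1}$ common edges. For large $q$, Theorem~\ref{thm:nibble} gives a
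cover by at most $(1+\varepsilon)\sigma^tq^{M-R}$ edges; when
$|\mathcal A|\le1$, such a cover exists trivially. Let $\mathcal D$
consist of the corresponding words.
\end{proof}

Like Theorem~\ref{thm:colouring}, Lemma~\ref{lem:parity} is proved by
repeated small improvements. We add a few new elements and let the old
ones withdraw from the region that the new ones cover.

\begin{lemma}\label{lem:paritystep}
Let $0<c<1$, and let $M$ be sufficiently large in terms of $c$ and $R$.
Suppose that $C\subseteq\FF_2^M$ has $a(C)=a$ and $b(C)=b\le2$. Then
there are $M'>M$ and $C'\subseteq\FF_2^{M'}$ such that
\begin{align}
 b(C')&\le c+e^{-c}b+\frac{c^2}4,\label{eq:bstep}\\
 1-a(C')&\le e^{-c}(1-a)+(1-e^{-c})(b-a)+\frac{c^2}4.\label{eq:astep}
\end{align}
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $M\to\infty$ and is uniform in $C$. Assume that
$M>2R$, and put $\ell=\binom MR$ and $\ell'=\binom{M-R}R$. Choose a
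dyadic rational $\rho\in(0,1)$ with $\rho\ell=c+o(1)$. Then
\[
 (1-\rho)^\ell=e^{-c}+o(1)
 \qquad\text{and}\qquad
 (1-\rho)^{\ell'}=e^{-c}+o(1).
\]
Choose a finite vector space $G$ over $\FF_2$ and a set $I\subseteq G$
with $|I|=\rho|G|$. Let $\Sigma$ be the direct sum of one copy of $G$
for each pair $(v,B)$, where $v\in\FF_2^M$, $B\subseteq[M]$ and
$|B|\in\{R,2R\}$, and of a further vector space over $\FF_2$. The last
summand serves to make $q=|\Sigma|$ large enough for
Lemma~\ref{lem:words}, with $\varepsilon=1/M$ and
$\sigma\in\{\rho,1-\rho\}$.

For $\omega\in\Sigma^M$, denote the $(v,B)$-component of $\omega_j$ by
$\omega_j^{v,B}$, and define
\[
 E_{v,B}=\Bigl\{\omega\in\Sigma^M:
 \sum_{j\in[M]\setminus B}\omega_j^{v,B}\in I\Bigr\}.
\]
These events involve different components, so they are independent, and
each has probability $\rho$. If $A\subseteq B$, then $E_{v,B}$ does not
depend on the coordinates in $A$. If $A\not\subseteq B$, then the sum
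defining $E_{v,B}$ remains uniform when the coordinates outside $A$ are
fixed. Thus conditions (i) and (ii) of Lemma~\ref{lem:words} hold for
these events and for their complements.

\textbf{We apply Lemma~\ref{lem:words} in two ways.}
First, for each $v\in\FF_2^M$, let $\mathcal B_v$ consist of the
$2R$-element sets $B$ with $v+\one_B\in C$, together with the
$R$-element sets that lie in no such $B$. Let $\mathcal A_v$ consist of
the $R$-element sets that lie in exactly one member of $\mathcal B_v$.
Apply the lemma to $\mathcal A_v$, $\mathcal B_v$ and the events
$E_{v,B}$. We obtain $\mathcal D_v\subseteq\Sigma^M$ with
\[
 |\mathcal D_v|\le(1+1/M)\rho q^{M-R}.
\]
Second, for each $z\in C$, apply it to $\binom{[M]}R$,
$\binom{[M]}{2R}$ and the complements of the events $E_{z+\one_B,B}$. We
obtain $\mathcal D_z^*\subseteq\Sigma^M$ with
\[
 |\mathcal D_z^*|\le(1+1/M)(1-\rho)^{\ell'}q^{M-R}.
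\]
Put
\[
 \mathcal D=\bigcup_{v\in\FF_2^M}\bigl(\{v\}\times\mathcal D_v\bigr)
 \ \cup\ \bigcup_{z\in C}\bigl(\{z\}\times\mathcal D_z^*\bigr).
\]
Say that $(y,\omega)\in\FF_2^M\times\Sigma^M$ is \textit{reached} if
there are $A\in\binom{[M]}R$ and $(y+\one_A,\omega')\in\mathcal D$ such
that $\omega'$ agrees with $\omega$ outside $A$.

\textbf{We estimate the proportion of pairs that are reached.}
Suppose first that $X_C(y)=0$. Let $A\in\binom{[M]}R$ and $v=y+\one_A$.
For every $2R$-element set $B\supseteq A$, we have
$v+\one_B=y+\one_{B\setminus A}\notin C$. Hence $A$ itself is the only
member of $\mathcal B_v$ containing $A$. By the choice of
$\mathcal D_v$, the pair $(y,\omega)$ is reached whenever
$\omega\in E_{y+\one_A,A}$. As this holds for every $A$, the pair is
reached for a proportion at least $1-(1-\rho)^\ell$ of the words
$\omega$.

Now suppose that $X_C(y)\ge1$, and write $y=z+\one_{A'}$ with $z\in C$
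and $|A'|=R$. By the choice of $\mathcal D_z^*$, the pair $(y,\omega)$
is reached whenever
\begin{equation}\label{eq:avoid}
 \omega\notin E_{z+\one_B,B}
 \qquad\text{for every $2R$-element set }B\supseteq A'.
\end{equation}
This holds for a proportion $(1-\rho)^{\ell'}$ of the words $\omega$.
If $X_C(y)=1$, then the remaining pairs are reached as well. Indeed,
suppose that $B$ violates \eqref{eq:avoid}, and put $A=B\setminus A'$
and $v=z+\one_B=y+\one_A$. Then $B\in\mathcal B_v$, so
$A\notin\mathcal B_v$. Any $B'\in\mathcal B_v$ containing $A$ satisfies
$y+\one_{B'\setminus A}\in C$, which forces $B'\setminus A=A'$. Thus $B$
is the only member of $\mathcal B_v$ containing $A$. Since
$\omega\in E_{v,B}$, a word of $\mathcal D_v$ agrees with $\omega$
outside $A$.

The proportion of $y$ with $X_C(y)\ge2$ is at most $b-a$. Hence the
proportion of pairs that are not reached is at most
\begin{equation}\label{eq:unreached}
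 (1-\rho)^\ell(1-a)+\bigl(1-(1-\rho)^{\ell'}\bigr)(b-a)
 =e^{-c}(1-a)+(1-e^{-c})(b-a)+o(1).
\end{equation}

\textbf{It remains to return to binary vectors.}
We use the syndrome map of the extended Hamming code in each of $M$
groups of coordinates, a standard device in coding theory~\cite{CHLL}.
Put $M'=Mq$, index the coordinates of $\FF_2^{M'}$ by $[M]\times\Sigma$,
and define
\[
 \Phi(x)=\left(
 \Bigl(\sum_{\xi\in\Sigma}x_{j,\xi}\Bigr)_{j\in[M]},\
 \Bigl(\sum_{\xi\in\Sigma}x_{j,\xi}\,\xi\Bigr)_{j\in[M]}\right)
 \in\FF_2^M\times\Sigma^M.
\]
If $\Phi(x)=(y,\omega)$, then changing the coordinate $(j,\xi)$ of $x$
adds $1$ to $y_j$ and $\xi$ to $\omega_j$. In particular, the linear map
$\Phi$ is surjective. Let $C'=\Phi^{-1}(\mathcal D)$. If $(y,\omega)$ is
reached by means of $A$ and $\omega'$, then changing the $R$ coordinates
$(j,\omega'_j-\omega_j)$, $j\in A$, moves $x$ into $C'$. Therefore
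$1-a(C')$ is at most the quantity in \eqref{eq:unreached}, which gives
\eqref{eq:astep} for large $M$. Also,
\[
 b(C')=\binom{Mq}R\frac{|\mathcal D|}{2^Mq^M}
 \le\left(1+\frac1M\right)\frac{M^R}{R!\,\ell}
 \Bigl(\rho\ell+(1-\rho)^{\ell'}b\Bigr)
 =c+e^{-c}b+o(1),
\]
which gives \eqref{eq:bstep}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
Let $0<c\le1/4$ and $J=\lceil c^{-3/2}\rceil$, so that
$Jc^2\le2\sqrt c\le1$. Start with the empty subset $C_0$ of a space of
arbitrarily large dimension, and apply Lemma~\ref{lem:paritystep}
repeatedly to obtain $C_1,\ldots,C_J$. Write $a_j=a(C_j)$ and
$b_j=b(C_j)$. Adding \eqref{eq:bstep} and \eqref{eq:astep} gives
\[
 b_{j+1}-a_{j+1}
 \le b_j-a_j+(c-1+e^{-c})+\frac{c^2}2
 \le b_j-a_j+c^2.
\]
Hence $b_j-a_j\le2\sqrt c$ and $b_j\le1+2\sqrt c\le2$ for $j\le J$, so
all $J$ applications are legitimate. Iterating \eqref{eq:astep}, we
obtain
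\[
 1-a_J\le e^{-cJ}+2\sqrt c+\frac{Jc^2}4\le e^{-1/\sqrt c}+3\sqrt c.
\]
For sufficiently small $c$, the set $C_J$ has the required properties.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\subsection{Covering almost all sets}

The results of the two preceding sections combine to give a family that
nearly meets the counting bound and misses only a small proportion of
the $s$-element sets.

\begin{lemma}\label{lem:almost}
Let $\varepsilon>0$, and let $s$ be sufficiently large in terms of
$\varepsilon$ and $R$. For every $n\ge s$, there is a random family
$\mathcal F\subseteq\binom{[n]}{s-R}$ such that
\begin{itemize}
\item[\textup{(i)}] each member of $\binom{[n]}{s-R}$ belongs to
$\mathcal F$ with probability at most $(1+\varepsilon)/\binom sR$;
\item[\textup{(ii)}] each member of $\binom{[n]}s$ contains a member of
$\mathcal F$ with probability at least $1-\varepsilon$.
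\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta>0$ be small in terms of $\varepsilon$ and $R$. By
Lemma~\ref{lem:parity}, choose $M$ and $C\subseteq\FF_2^M$ with
\[
 a(C)\ge1-\eta,\qquad b(C)\le1+\eta,\qquad
 \frac{M^R}{R!}\le(1+\eta)\binom MR.
\]
Keep $M$ and $C$ fixed, let $s\to\infty$, and put
$q=\lfloor s/M\rfloor$. Let $h$ be the colouring with values in $\ZZ_q$
given by Theorem~\ref{thm:colouring}, with $\eta$ in place of
$\varepsilon$. Lemma~\ref{lem:words}, with $\mathcal A=\binom{[M]}R$ and
$\mathcal B=\emptyset$, gives a set $\mathcal D\subseteq\ZZ_q^M$ of size
at most $(1+\eta)q^{M-R}$ such that, for every $A\in\binom{[M]}R$, every
word agrees outside $A$ with a word of $\mathcal D$.

Assign to each vertex of $[n]$ a uniform \textit{part} in $[M]$ and a
uniform \textit{label} in $[0,1]$. Choose also a uniform vector
$z\in\FF_2^M$ and uniform shifts $\tau_{j,e}\in\ZZ_q$ for $j\in[M]$ and
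$e\in\FF_2$. All choices are independent, and the labels are almost
surely distinct. For $S\subseteq[n]$, let $S_j$ be the sample formed by
the labels of the vertices of $S$ in part $j$. Define $y(S)\in\FF_2^M$
and $\omega(S)\in\ZZ_q^M$ by
\[
 y_j(S)=z_j+|S_j|\pmod2,
 \qquad
 \omega_j(S)=h(S_j)+\tau_{j,y_j(S)},
\]
and put
\[
 \mathcal F=\left\{S\in\binom{[n]}{s-R}:
 y(S)\in C\text{ and }\omega(S)\in\mathcal D\right\}.
\]

For fixed $S$, the pair $(y(S),\omega(S))$ is uniform in
$\FF_2^M\times\ZZ_q^M$. Hence
\[
 \PP(S\in\mathcal F)
 =\frac{|C|}{2^M}\cdot\frac{|\mathcal D|}{q^M}
 \le\frac{(1+\eta)^2}{\binom MRq^R}
 \le\frac{(1+\eta)^3+o(1)}{\binom sR},
\]
which gives (i).

To prove (ii), fix $Q\in\binom{[n]}s$. The vector $y(Q)$ is uniform and
independent of the parts and labels. With probability at least
$1-\eta$, there is $A\in\binom{[M]}R$ with $y(Q)+\one_A\in C$. In that
case, choose such an $A$ as a function of $y(Q)$. Expose $z$, all parts
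and labels, and the shifts $\tau_{j,y_j(Q)}$ for $j\in[M]$. These
determine $\omega(Q)$. Choose $\omega'\in\mathcal D$ agreeing with
$\omega(Q)$ outside $A$.

The shifts $\tau_{j,y_j(Q)+1}$ have not been exposed. Therefore,
independently for each $j\in A$, with probability $N_h(Q_j)/q$ there is
$x_j\in Q_j$ such that
\[
 h(Q_j-x_j)+\tau_{j,y_j(Q)+1}=\omega'_j.
\]
Suppose that this happens for every $j\in A$, and obtain $S$ from $Q$ by
deleting the $R$ corresponding vertices. Then $y(S)=y(Q)+\one_A$ and
$\omega(S)=\omega'$, so $S\in\mathcal F$.

By Chebyshev's inequality, all the sizes $|Q_j|$ are within $q^{2/3}$ of
$q$ with probability $1-o(1)$. Given these sizes and $y(Q)$, the $Q_j$
are independent uniform samples, so the conditional expectation of
$\prod_{j\in A}(N_h(Q_j)/q)$ is at least $(1-\eta)^R$. Thus $Q$ contains
a member of $\mathcal F$ with probability at least
$(1-\eta)^{R+1}-o(1)$. None of the estimates depends on $n$, and the
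lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We cover the remaining sets by the recursion of
Pikhurko~\cite{Pikhurko}, with the family of Lemma~\ref{lem:almost} in
place of his binomial random family.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $s>R$, put
\[
 \mu_s=\binom sR\,t(s,s-R).
\]
By \eqref{eq:counting}, it suffices to show that
$\limsup_{s\to\infty}\mu_s\le1$.

Fix $0<\delta<1/4$ and put $\eta=\delta^{R+1}$. For large $s$, let
$s_1=\lfloor(1-\delta)s\rfloor$ and $s_2=s-s_1$, so that $R<s_2<s$. Let
$n\ge s$. Take a random family $\mathcal F\subseteq\binom{[n]}{s_1-R}$
from Lemma~\ref{lem:almost}, applied with $s_1$ and $\eta$.
Independently, let $\mathcal H$ be the image of a minimum Tur\'an
$(n,s_2,s_2-R)$-system under a uniformly random permutation of $[n]$.
By \eqref{eq:counting}, each set of size $s_2-R$ belongs to $\mathcal H$
with probability at most $t(s_2,s_2-R)$.

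Let $\mathcal G$ consist of the sets $S\in\binom{[n]}{s-R}$ satisfying
at least one of the following conditions:
\begin{itemize}
\item[(a)] the $s_1-R$ smallest elements of $S$ form a member of
$\mathcal F$;
\item[(b)] the set of the $s_1$ smallest elements of $S$ contains no
member of $\mathcal F$, and the other $s_2-R$ elements form a member of
$\mathcal H$.
\end{itemize}
We claim that $\mathcal G$ is always a Tur\'an $(n,s,s-R)$-system. Given
$Q\in\binom{[n]}s$, let $Q'$ consist of its $s_1$ smallest elements, and
put $Q''=Q\setminus Q'$. If $Q'$ contains some $F\in\mathcal F$, then
$F\cup Q''$ satisfies (a). Otherwise, choose $H\in\mathcal H$ contained
in $Q''$; then $Q'\cup H$ satisfies (b). This proves the claim.

By Lemma~\ref{lem:almost} and the independence of $\mathcal F$ and
$\mathcal H$,
\[
 \frac{T(n,s,s-R)}{\binom n{s-R}}
 \le\frac{\E|\mathcal G|}{\binom n{s-R}}
 \le\frac{1+\eta}{\binom{s_1}R}+\eta\,t(s_2,s_2-R).
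\]
Let $n\to\infty$ and multiply by $\binom sR$. Since
$\eta\delta^{-R}=\delta$, we obtain
\begin{equation}\label{eq:recursion}
 \mu_s\le(1+o(1))
 \left(\frac{1+\eta}{(1-\delta)^R}+\delta\mu_{s_2}\right)
 \qquad\text{as }s\to\infty.
\end{equation}
In particular, $\mu_s\le O(1)+\mu_{s_2}/2$ for all large $s$, so the
sequence $(\mu_s)$ is bounded, by induction on $s$. As $s_2\to\infty$
with $s$, taking upper limits in \eqref{eq:recursion} gives
\[
 \limsup_{s\to\infty}\mu_s\le\frac{1+\delta^{R+1}}{(1-\delta)^{R+1}}.
\]
Letting $\delta\to0$ finishes the proof.
\end{proof}

\end{document}
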